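\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\z}{\bm{z}}
\newcommand{\cc}{\bm{c}}
\newcommand{\e}{\bm{e}}
\newcommand{\g}{\bm{g}}
\newcommand{\q}{\bm{q}}
\newcommand{\s}{\bm{s}}
\newcommand{\uu}{\bm{u}}
\newcommand{\vv}{\bm{v}}
\newcommand{\oo}{\bm{o}}
\newcommand{\Q}{\bm{Q}}
\newcommand{\dmin}{\delta_{\min}}

\title{Optimal evaluation complexity of a stochastic trust-region algorithm in random subspaces with matching lower bounds in fixed dimension}
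\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work determines how many noisy function evaluations are needed to find an $\epsilon$-stationary point of a smooth nonconvex function of $n$ variables. For an $L$-Lipschitz gradient, an initial gap $\Delta$, and independent noise of variance at most $\sigma^2$, the minimax expected number of evaluations is shown to be of order
\[
\frac{nL\Delta}{\epsilon^2}+\frac{n^2\sigma^2L^3\Delta}{\epsilon^6}
\]
for every $n\ge 23$, with absolute constants and no logarithmic factors. The upper bound is attained, for every subspace dimension, by a variant of the STARS algorithm of Dzahini and Wild. The lower bound holds for all randomized algorithms, already under additive Gaussian noise, and does not require $n$ to grow with $1/\epsilon$. The same construction shows, for every $n\ge9$, that $\Omega(nL\Delta/\epsilon^2)$ exact function values, or $\Omega(L\Delta/\epsilon^2)$ exact values and gradients, are necessary. In particular, gradient descent is optimal in fixed dimension. The formula above is shown to fail for $n\le5$, and the dimensions $6\le n\le22$ are left open.
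\end{abstract}

\section{Introduction.}

When every value of an objective is the output of a stochastic simulation, the cost of optimizing it is essentially the number of simulations run. This paper studies that cost for the derivative-free problem
\begin{equation}\label{eq:problem}
\min_{\x\in\R^n}f(\x),\qquad f(\x)=\E_\theta[f_\theta(\x)],
\end{equation}
where $\nabla f$ is $L$-Lipschitz, $f(\bm 0)-\inf f\le\Delta$, and each evaluation returns $f_\theta(\x)$ for a fresh $\theta$, with variance at most $\sigma^2$. The goal is a point with $\norm{\nabla f(\x)}\le\epsilon$. Throughout,
\[
\Lambda:=L\Delta/\epsilon^2 .
\]

Dzahini and Wild~\cite{DW} introduced STARS, which runs the stochastic trust-region method STORM~\cite{BCMS,CMS} in random subspaces of dimension $p$. Their main theorem bounds the expected number of iterations by $\mathcal O(\epsilon^{-2})$, provided that the subspace, the model, and the estimates are simultaneously good with probability above $1/2$. The constant depends on $n$ through the model accuracy, and the price of an iteration grows as the radius shrinks, so the theorem leaves the number of evaluations undetermined. Later analyses of stochastic trust-region methods give about $\epsilon^{-6}$ evaluations under independent noise~\cite{HSP,JSX}. In random subspaces, $\mathcal O(n\epsilon^{-2})$ evaluations suffice without noise~\cite{CS}, and $\tilde{\mathcal O}(\epsilon^{-4})$ suffice when common random numbers are available~\cite{DSC,SCD}. For randomized gradient methods, the rate $n\epsilon^{-2}$ without noise is classical~\cite{GL,NS}, and the rate $n^2\epsilon^{-6}$ under independent noise is due to Akhavan et al.~\cite{ACPT}.

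It is natural to ask whether these rates can be improved. Carmon et al.~\cite{CDHS} proved that $\Omega(\Lambda)$ gradients are necessary when $n$ is polynomially large in $\Lambda$. The work closest to the present one is that of Xia and Yuan~\cite{XY}, who proved that $\Omega(n\Lambda)$ exact values are necessary when $n\ge C\Lambda\log(2+\Lambda)$; see~\cite{PTJ} for a deterministic counterpart. They also obtained an $\Omega(n\epsilon^{-4})$ bound in a different noise model, where Lipschitz sample functions may be reused. Under independent noise, a factor $n^2$ is known to be necessary for strongly convex problems~\cite{Shamir}, but we know of no lower bound of order $n^2\epsilon^{-6}$ for~\eqref{eq:problem}. Moreover, none of the nonconvex bounds above applies to a given dimension as $\epsilon\to0$. With exact values, $\mathcal O(\log\Lambda)$ calls suffice for $n=1$~\cite{CBS}, and the deterministic complexity is $\Theta(\sqrt\Lambda)$ for $n=2$~\cite{HZ}. Hollender and Zampetakis~\cite{HZ} asked for the complexity in fixed dimension $n\ge3$ (see~\cite{ZSS} for a recent account), and Xia and Yuan asked whether linear dependence on $\Delta$ becomes optimal above some dimension threshold.

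The main result of this work, Theorem~\ref{thm:main}, is that the minimax cost of~\eqref{eq:problem} is of order
\begin{equation}\label{eq:rate}
\Psi:=\frac{nL\Delta}{\epsilon^2}+\frac{n^2\sigma^2L^3\Delta}{\epsilon^6}
\end{equation}
for all $n\ge23$, all $\sigma\ge0$, and all $\Lambda$ above an absolute constant. For the upper bound, Theorem~\ref{thm:upper} sharpens the complexity theorem of~\cite{DW} for a variant of STARS that uses the values of $L$, $\sigma$, and $\epsilon$. The variant needs $\mathcal O(n\Lambda/p)$ iterations and $\mathcal O(\Psi)$ evaluations for every $p$. Since the rate itself was known for gradient methods, the principal contribution is the lower bound, Theorem~\ref{thm:lower}. It establishes the noise term of~\eqref{eq:rate}, and it replaces the condition $n\ge C\Lambda\log(2+\Lambda)$ of~\cite{XY} by $n\ge9$. For unconstrained problems with exact oracles and no Lipschitz bound on $f$ itself, it therefore answers both questions above in every dimension $n\ge9$. Some restriction on $n$ is unavoidable, as Proposition~\ref{prop:low} shows.

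The hard functions are valleys along hidden paths, an idea that goes back to Vavasis~\cite{Vavasis} and was developed in~\cite{BM,HZ}. The new ingredient is a recursive nesting of valleys at doubly exponential scales. It fits $\Omega(\Lambda)$ sequential steps into a fixed dimension and loses only one constant factor over all scales. Placing a hidden direction in each step, and treating exact values as linear measurements of it, also appear in~\cite{XY}. The way calls are charged to steps is in the spirit of Aaronson's adversary argument for local search~\cite{Aaronson}.

Section~\ref{sec:method} describes the oracle model and the algorithm, and Section~\ref{sec:upper} proves the upper bound. Section~\ref{sec:hard} constructs the hard objectives. Section~\ref{sec:lower} proves the lower bound and the main theorem. Two proofs are deferred to the Appendix.

\section{Oracle model and random subspace trust-region method.}\label{sec:method}

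This section fixes the measure of cost and states the algorithm. Vectors and matrices are written in boldface, and norms are Euclidean or spectral. The letters $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\subsection{Oracle model.}

Let $\mathcal F_n(L,\Delta)$ be the set of differentiable $f:\R^n\to\R$ with $L$-Lipschitz gradient and $f(\bm 0)-\inf f\le\Delta$. As in the model construction of~\cite{DW}, different evaluations use independent samples.

\begin{assumption}\label{ass:noise}
A call at $\x$ returns $f_\theta(\x)$, where $\theta$ is independent of everything generated before the call, $\E[f_\theta(\x)]=f(\x)$, and $\operatorname{Var}[f_\theta(\x)]\le\sigma^2$.
\end{assumption}

An \emph{algorithm} is any measurable, possibly randomized rule that knows $n,L,\Delta,\sigma,\epsilon$, makes finitely many adaptive calls anywhere in $\R^n$, and returns a point $\hat\x$. The returned point need not have been evaluated.

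\begin{definition}
An algorithm is \emph{correct} if $\pr(\norm{\nabla f(\hat\x)}\le\epsilon)\ge1/2$ for every $f\in\mathcal F_n(L,\Delta)$ and every oracle under consideration. Its \emph{cost} is its worst-case expected number of calls. The infimum of the costs of correct algorithms under Assumption~\ref{ass:noise} is denoted by $\mathcal N$.
\end{definition}

\subsection{The algorithm and its stochastic process.}

Algorithm~1 follows the steps of STARS with linear models, and differs from the version in~\cite{DW} in four respects. The subspace matrices have orthonormal columns, as in~\cite{CS}. The radius has a floor instead of a cap. The model comes from central differences whose spacing is proportional to $\sqrt{n/p}$ times the radius. Finally, the ratio test is optional.

\medskip
\noindent\fbox{\begin{minipage}{0.97\linewidth}
\textbf{Algorithm 1.}

\smallskip
\textbf{[0] Initialization.} Let $n\ge2$ and $1\le p\le n$. Set $\vartheta=1/64$, $\delta_0=\dmin=\frac{\epsilon}{10L}\sqrt{p/n}$, $\x_0=\bm 0$, and $k=0$.

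\smallskip
\textbf{[1] Subspace model.} Draw $\Q_k=[\q_1\ \cdots\ \q_p]$ uniformly among the $n\times p$ matrices with orthonormal columns. Set $h_k=\vartheta\delta_k\sqrt{n/p}$ and $\pi_k=1+\lfloor p\sigma^2/(\vartheta L\delta_kh_k)^2\rfloor$. With $\bar f$ denoting an average of $\pi_k$ calls, let
\[
(\g_k)_i=\frac{\bar f(\x_k+h_k\q_i)-\bar f(\x_k-h_k\q_i)}{2h_k},\qquad i=1,\dots,p.
\]
\textbf{[2] Step.} Set $\s_k=-\delta_k\g_k/\norm{\g_k}$. If $\g_k=\bm0$, go to [4] and declare failure.

\smallskip
\textbf{[3] Estimates (optional).} Let $f_k^0$ and $f_k^s$ be averages of $1+\lfloor\sigma^2/(\vartheta L\delta_k^2)^2\rfloor$ calls at $\x_k$ and at $\x_k+\Q_k\s_k$. Set $\rho_k=(f_k^0-f_k^s)/(\delta_k\norm{\g_k})$.

\smallskip
\textbf{[4] Updates.} If $\norm{\g_k}\ge2L\delta_k$, and also $\rho_k\ge1/4$ when [3] is used (\textbf{success}), set $\x_{k+1}=\x_k+\Q_k\s_k$ and $\delta_{k+1}=2\delta_k$. Otherwise (\textbf{failure}), set $\x_{k+1}=\x_k$ and $\delta_{k+1}=\max\{\delta_k/2,\dmin\}$. Increase $k$ and go to [1].
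\end{minipage}}
\medskip

We write $\E_k$ and $\pr_k$ for expectation and probability conditioned on everything generated before iteration $k$. Note that $\delta_k/\dmin$ is always a nonnegative integer power of $2$.

\section{Probabilistic models and expected complexity of the method.}\label{sec:upper}

This section first quantifies the quality of the subspaces and of the models, and then derives the upper bound from a drift inequality. Two classical inequalities are used here and in Section~\ref{sec:lower}; see~\cite[Sections~4.8 and~5.7]{BGL}. For the uniform distribution on the unit sphere of $\R^{\mu+1}$ and a $C^1$ function $g$ with spherical gradient $\nabla g$,
\begin{equation}\label{eq:sphere}
\operatorname{Var}(g)\le\frac1\mu\E\norm{\nabla g}^2,\qquad
\E[g^2\log g^2]-\E[g^2]\log\E[g^2]\le\frac2\mu\E\norm{\nabla g}^2 .
\end{equation}

\subsection{Quality of the subspaces and models.}

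The first lemma shows that the long spacing $h_k$ causes only an error of order $L\delta_k$. This use of the Poincar\'e inequality is inspired by~\cite{ACPT}.

\begin{lemma}\label{lem:model}
Let $\bm\xi_k:=\g_k-\Q_k^\top\nabla f(\x_k)$. Then
\[
\E_k\norm{\bm\xi_k}^2\le4\vartheta^2L^2\delta_k^2,\qquad
\pr_k\Big(\norm{\Q_k^\top\nabla f(\x_k)}\ge\tfrac14\sqrt{p/n}\,\norm{\nabla f(\x_k)}\Big)\ge0.29 .
\]
\end{lemma}

\begin{proof}
The function
\[
b(\q)=\frac{f(\x_k+h_k\q)-f(\x_k-h_k\q)}{2h_k}-\q^\top\nabla f(\x_k)
\]
is odd, and its gradient has norm at most $Lh_k$ on the unit sphere. Each $\q_i$ is uniform on that sphere, so~\eqref{eq:sphere} gives $\E_k[b(\q_i)^2]\le L^2h_k^2/(n-1)$. Given $\Q_k$, the noise in $(\g_k)_i$ is centered with variance at most $\sigma^2/(2\pi_kh_k^2)$. Hence
\[
\E_k\norm{\bm\xi_k}^2\le\frac{pL^2h_k^2}{n-1}+\frac{p\sigma^2}{2\pi_kh_k^2}\le\Big(2+\frac12\Big)\vartheta^2L^2\delta_k^2 .
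\]
For a unit vector $\vv$, the variable $\norm{\Q_k^\top\vv}^2$ has mean $p/n$ and second moment $\frac{p(p+2)}{n(n+2)}\le3p^2/n^2$. By the Paley--Zygmund inequality, it is at least $p/(16n)$ with probability at least $(15/16)^2/3>0.29$.
\end{proof}

\subsection{Expected complexity result.}

The next lemma uses a potential of the kind employed in~\cite{BCMS,CMS,DW}. As in~\cite{RVZ}, the effect of wrongly accepted steps is bounded in expectation. Good iterations then need not occur with probability above $1/2$.

\begin{lemma}\label{lem:drift}
Let $\Phi_k:=f(\x_k)-\inf f+L\delta_k^2/4$. With or without Step~[3],
\[
\E_k[\Phi_{k+1}-\Phi_k]\le L\dmin^2\Big(-\frac5{32}+\frac6{32}\,\bm1\{\norm{\nabla f(\x_k)}\le\epsilon\}\Big).
\]
\end{lemma}

\begin{proof}
By smoothness,
\begin{equation}\label{eq:descent}
f(\x_k+\Q_k\s_k)-f(\x_k)\le-\delta_k\norm{\g_k}+\delta_k\norm{\bm\xi_k}+L\delta_k^2/2 .
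\end{equation}
A success therefore gives $\Phi_{k+1}-\Phi_k\le-\frac34L\delta_k^2+\delta_k\norm{\bm\xi_k}$. A failure gives $\Phi_{k+1}-\Phi_k=-\frac3{16}L\delta_k^2$ if $\delta_k>\dmin$, and $0$ otherwise. Lemma~\ref{lem:model} gives $\E_k[\delta_k\norm{\bm\xi_k}]\le L\delta_k^2/32$. This proves the claim when $\delta_k>\dmin$, and also when $\delta_k=\dmin$ and $\norm{\nabla f(\x_k)}\le\epsilon$.

In the remaining case it suffices to show that success has probability at least $1/4$. Consider the events
\[
\norm{\Q_k^\top\nabla f(\x_k)}\ge\tfrac52L\delta_k,\qquad \norm{\bm\xi_k}\le\tfrac12L\delta_k,
\]
and, if Step~[3] is performed, the event that $f_k^0-f_k^s$ is within $L\delta_k^2/2$ of the true decrease. By Lemma~\ref{lem:model} and Chebyshev's inequality, they occur together with probability at least $0.29-16\vartheta^2-8\vartheta^2\ge1/4$. When they do, $\norm{\g_k}\ge2L\delta_k$. By~\eqref{eq:descent}, the true decrease is then at least $\delta_k\norm{\g_k}/2$, and so $\rho_k\ge1/4$.
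\end{proof}

The upper bound follows. Its first part is the counterpart of the main theorem of~\cite{DW}.

\begin{theorem}\label{thm:upper}
Let $f\in\mathcal F_n(L,\Delta)$, let $\Lambda\ge1$, and let Assumption~\ref{ass:noise} hold.
\begin{itemize}
\item[(i)] The time $\tau_\epsilon:=\inf\{k:\norm{\nabla f(\x_k)}\le\epsilon\}$ satisfies $\E[\tau_\epsilon]\le640\,n\Lambda/p+2$.
\item[(ii)] If $k_{\max}=\lceil1600\,n\Lambda/p\rceil+4$ and $\hat\x$ is drawn uniformly from $\x_0,\dots,\x_{k_{\max}-1}$, then $\pr(\norm{\nabla f(\hat\x)}\le\epsilon)\ge1/2$.
\item[(iii)] Without Step~[3], and for every $p$, the expected number of calls before iteration $\tau_\epsilon$ and the number of calls in (ii) are at most $C\Psi$. The same holds with Step~[3] if $p\ge n^{1/3}$.
\end{itemize}
\end{theorem}

\begin{proof}
We have $\Phi_k\ge0$ and $\Phi_0/(L\dmin^2)\le100\,n\Lambda/p+1/4$. Summing Lemma~\ref{lem:drift} over $k<\min\{\tau_\epsilon,k'\}$ and letting $k'\to\infty$ gives (i). Summing it over $k<k_{\max}$ gives
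\[
\pr(\norm{\nabla f(\hat\x)}\le\epsilon)\ge\frac56-\frac{16\,\Phi_0}{3k_{\max}L\dmin^2}\ge\frac12 .
\]
Since $\delta_k\ge\dmin$, Step~[1] makes at most $Cp(1+n\sigma^2L^2/\epsilon^4)$ calls, and Step~[3] makes at most $C(1+(n/p)^2\sigma^2L^2/\epsilon^4)$. Multiplying by $Cn\Lambda/p$ proves (iii), because $(n/p)^2\le pn$ when $p\ge n^{1/3}$.
\end{proof}

\section{Construction of the hard objectives.}\label{sec:hard}

Write $\x=(t,\y)\in\R\times\R^{n-1}$, call $t$ the \emph{time}, and denote time derivatives by dots. Up to two end corrections, the objective will be $-t$ plus a function that vanishes on a hidden path and equals $2t$ far from it. It thus decreases in $t$ along the path and increases in $t$ away from it. A valley of depth $d$ with bounded curvature has width at least of order $\sqrt d$, so a plain valley can be followed in long strides. To prevent this, the valley is repeatedly widened into a flat basin. Inside the basin, a smaller copy of the whole construction leads to the hidden point where the valley resumes.

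Section~\ref{sec:wells} introduces the elementary pieces, Section~\ref{sec:blocks} nests them, and Section~\ref{sec:objective} defines the objective.

\subsection{Wells.}\label{sec:wells}

For $d,r\ge0$, let
\[
U(d,r):=\begin{cases}2r^2-r^4/d,&r^2<d,\\ d,&r^2\ge d.\end{cases}
\]
Then $0\le U\le d$. For $d>0$, the partial derivatives are $U_r=4r(1-r^2/d)_+$ and $U_d=\min\{1,r^4/d^2\}$. For $d=0$, we put $U_r=0$ and $U_d=1$. Note that
\begin{equation}\label{eq:dichotomy}
U_r\ge r\quad\text{if }r^2<3d/4,\qquad\qquad U_d\ge9/16\quad\text{if }r^2\ge3d/4 .
\end{equation}

\begin{definition}
A \emph{well} on a time interval is a function $W(t,\y)=U(d(t),r)$ with $r=(\norm{\y-\z(t)}-w(t))_+$. The depth $d\ge0$, the center $\z$, and the inner radius $w\ge0$ are required to be $C^1$ and piecewise polynomial, with
\begin{equation}\label{eq:admissible}
|\dot d|\le C\sqrt d,\qquad|\ddot d|\le C,\qquad\norm{\dot\z}+|\dot w|\le C,\qquad(\norm{\ddot\z}+|\ddot w|)\sqrt d\le C .
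\end{equation}
\end{definition}

The following routine lemma is proved in the Appendix.

\begin{lemma}\label{lem:well}
A well is $C^1$, and its gradient is $C$-Lipschitz. Its value and gradient at time $t$ depend only on $d,\z,w$ and their first derivatives at $t$. The vector $\nabla_{\y}W$ has norm $U_r$ and is a nonnegative multiple of $\y-\z$. Moreover,
\begin{equation}\label{eq:well}
|\partial_tW-\dot d\,U_d|\le CU_r,\qquad|\dot d|\,U_d\le Cr .
\end{equation}
\end{lemma}

\subsection{Nested blocks.}\label{sec:blocks}

Fix an absolute constant $M_*>1$ so large that, whenever $M_0\ge M_*$, the numbers $M_\ell:=M_0^{(16/13)^\ell}$ satisfy
\begin{equation}\label{eq:large}
6M_\ell^{-1/140}\le4^{-\ell}e^{-30}\qquad\text{for all }\ell\ge1 .
\end{equation}
Given $T\ge M_*^{16/13}$, choose an integer $K\ge1$ and $M_0\in[M_*,M_*^{16/13})$ with $M_K=T$. Put $R_\ell:=M_\ell^{4/5}$. For $\ell\ge1$,
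\begin{equation}\label{eq:scales}
\frac{R_{\ell-1}}{R_\ell}=\frac{\sqrt{M_\ell}}{R_{\ell-1}}=M_\ell^{-3/20},\qquad
\frac{R_\ell}{M_{\ell-1}}=M_\ell^{-1/80},\qquad
\frac{M_{\ell-1}}{M_\ell}=M_\ell^{-3/16}.
\end{equation}
In particular, $\sqrt{2M_\ell+1}\le R_{\ell-1}$ and $3R_{\ell-1}\le R_\ell\le M_{\ell-1}$.

Let $\varphi(s)=3s^2-2s^3$ on $[0,1]$, with $\varphi=0$ on $(-\infty,0]$ and $\varphi=1$ on $[1,\infty)$. Put $a_\ell(t):=2t\,\varphi(t/R_\ell)$. This function is nondecreasing, vanishes for $t\le0$, and equals $2t$ for $t\ge R_\ell$.

A \emph{direction} is a uniformly distributed unit vector of $\R^{n-1}$, and all directions are independent. A \emph{block of level $\ell$} is a random function $G_\ell(t,\y)$ together with an \emph{exit point} $\e$, which is $R_\ell$ times a direction. A block of level $0$ has a single direction $\uu$, the exit point $\e=R_0\uu$, and
\begin{equation}\label{eq:leaf}
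G_0(t,\y):=U\big(a_0(t),\norm{\y-\lambda(t)\e}\big),\qquad\lambda(t)=\varphi\Big(\frac{t-M_0+R_0}{R_0}\Big).
\end{equation}
For $\ell\ge1$, let
\[
B_\ell:=\Big\lfloor\frac{M_\ell-2R_\ell}{M_{\ell-1}+2R_\ell}\Big\rfloor,\qquad
t_i:=M_\ell-(B_\ell-i)(M_{\ell-1}+2R_\ell),\quad0\le i\le B_\ell,
\]
so that $t_0\ge2R_\ell$ and $t_{B_\ell}=M_\ell$. A block of level $\ell$ consists of $B_\ell$ \emph{rounds}. Round $i$ occupies $[t_{i-1},t_i]$. It has its own direction $\vv_i$ and its own independent \emph{child} block of level $\ell-1$. Put $\cc_0=\bm0$, $\cc_i=R_\ell\vv_i$, and $\e=\cc_{B_\ell}$. Outside the rounds, set
\[
G_\ell:=U(a_\ell(t),\norm{\y})\quad\text{for }t\le t_0,\qquad G_\ell:=U(2t,\norm{\y-\e})\quad\text{for }t\ge M_\ell .
\]
Within round $i$, write $s=t-t_{i-1}$ and $\cc=\cc_{i-1}$, and let $G'$ and $\e'$ be the child and its exit point. The round has three phases.
\begin{itemize}
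\item[(a)] \emph{The basin opens and the child runs.} For $0\le s\le M_{\ell-1}$, with $w=2R_{\ell-1}\varphi(s/R_{\ell-1}-1)$,
\[
G_\ell:=G'(s,\y-\cc)+U\big(2t-a_{\ell-1}(s),(\norm{\y-\cc}-w)_+\big).
\]
\item[(b)] \emph{The depth passes to the child's exit.} For $0\le s-M_{\ell-1}\le R_\ell$, with $b=2t_{i-1}\big[1-\varphi\big(\frac{s-M_{\ell-1}}{R_\ell}\big)\big]$,
\[
G_\ell:=U\big(2t-b,\norm{\y-\cc-\e'}\big)+U\big(b,(\norm{\y-\cc}-2R_{\ell-1})_+\big).
\]
\item[(c)] \emph{The valley moves to a fresh location.} For $R_\ell\le s-M_{\ell-1}\le2R_\ell$, with $\lambda=\varphi\big(\frac{s-M_{\ell-1}}{R_\ell}-1\big)$,
\[
G_\ell:=U\big(2t,\norm{\y-(1-\lambda)(\cc+\e')-\lambda\cc_i}\big).
\]
\end{itemize}
We put $\lambda=0$ in phases (a) and (b), and call the second term in these two phases the \emph{wall}. The essential point of the next lemma is that its constants do not deteriorate with the level.

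\begin{lemma}\label{lem:block}
There are absolute constants $C,c_0>0$ such that every realization of a block of level $\ell$ has the following properties.
\begin{itemize}
\item[(i)] $G_\ell=U(a_\ell(t),\norm{\y})$ for $t\le2R_\ell$, and $G_\ell=U(2t,\norm{\y-\e})$ for $t\ge M_\ell$.
\item[(ii)] $0\le G_\ell\le a_\ell(t)$, and $G_\ell=a_\ell(t)$ if $t\le M_\ell$ and $\norm{\y}\ge2R_\ell$. During round $i$, $G_\ell=2t$ whenever $\norm{\y-(1-\lambda)\cc_{i-1}-\lambda\cc_i}\ge3R_{\ell-1}$.
\item[(iii)] $G_\ell$ is $C^1$, and its gradient is $C$-Lipschitz.
\item[(iv)] $\norm{\nabla(G_\ell-t)}\ge c_0$ for $t\ge R_\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $\ell$. Property (i) follows from $t_0\ge2R_\ell$ and $M_0\ge3R_0$.

\medskip\noindent\textbf{Part 1 (property (ii)).}
For $\ell=0$, use $\sqrt{2M_0}\le R_0$. For $\ell\ge1$, the depths in each phase add up to $2t$, where the child counts with depth $a_{\ell-1}(s)$. Every term equals its depth at distance at least $3R_{\ell-1}$ from $(1-\lambda)\cc_{i-1}+\lambda\cc_i$. This follows from the induction hypothesis, $\norm{\e'}=R_{\ell-1}$, and $\sqrt{2M_\ell}\le R_{\ell-1}$. Since $\norm{\cc_i}\le R_\ell$ and $3R_{\ell-1}\le R_\ell$, property (ii) follows.

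\medskip\noindent\textbf{Part 2 (property (iii)).}
We first check that every $U$-term in the definition satisfies~\eqref{eq:admissible}. We have $0\le\varphi'\le3/2$, $|\varphi''|\le6$, and $\varphi'^2\le12(1-\varphi)$.
\begin{itemize}
\item For $s=t/R_\ell\in[0,1]$, we have $a_\ell\ge2R_\ell s^3$ and $0\le\dot a_\ell\le18s^2$. Hence $\dot a_\ell^2\le Ca_\ell$. Also $\dot a_\ell+|\ddot a_\ell|\le C$.
\item The wall in (a) has depth at least $2t_{i-1}\ge1$, and this depth has bounded first and second derivatives.
\item In (b), $|\ddot b|\le CM_\ell/R_\ell^2\le C$ and $\dot b^2\le C(M_\ell/R_\ell^2)b\le Cb$. The other depth is at least $2M_{\ell-1}$, and its derivative lies in $[2,2+3M_\ell^{1/5}]$. Here $M_\ell^{1/5}\le\sqrt{M_{\ell-1}}$.
\item Each motion of a center or of an inner radius covers a distance at most $3R$ in a time $R$, while the depth is at most $R^2$. Here $R=R_{\ell-1}$ in (a), $R=R_\ell$ in (c), and $R=R_0$ in~\eqref{eq:leaf}.
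\end{itemize}
At the ends of each phase, the depths, centers, and inner radii match to first order, by (i) and $\varphi'(0)=\varphi'(1)=0$. A well appears or disappears only when $d=\dot d=0$, where its value and gradient vanish. Hence $G_\ell$ is $C^1$.

Except in phase (a) with $s\ge2R_{\ell-1}$, the function $G_\ell$ is a sum of at most two wells. In that exceptional range the wall does not depend on time, and by (ii),
\begin{equation}\label{eq:separate}
G_\ell=\begin{cases}G'(s,\y-\cc),&\norm{\y-\cc}\le2R_{\ell-1},\\ 2s+\text{wall},&\norm{\y-\cc}\ge2R_{\ell-1}.\end{cases}
\end{equation}
Every segment splits into finitely many pieces, each lying in one of these regions. Thus the Lipschitz constant of $\nabla G_\ell$ is at most the maximum of an absolute constant and that of $\nabla G'$. This proves (iii).

\medskip\noindent\textbf{Part 3 (property (iv)).}
We show that, for a small absolute constant $\eta>0$, the conditions $t\ge R_\ell$ and $\norm{\nabla_{\y}G_\ell}\le\eta$ imply $|\partial_tG_\ell-1|\ge1/16$. Consider first a single well with $\dot d\ge2$ and $U_r\le\eta$. By~\eqref{eq:dichotomy} and~\eqref{eq:well},
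\begin{equation}\label{eq:either}
\text{either}\quad\partial_tW\le C\eta\quad\text{or}\quad\partial_tW\ge9/8-C\eta .
\end{equation}
This settles level $0$, the times outside the rounds, and phase (c). Four cases remain.

\emph{Case 1: phase (a) with $s\le R_{\ell-1}$.} There are two wells centered at $\cc$, with $r=\norm{\y-\cc}$ and with depths $a:=a_{\ell-1}(s)\le2R_{\ell-1}$ and $d:=2t-a\ge4R_\ell$. Their $\y$-gradients point in the same direction, so both have $U_r\le\eta$. If $r^2<3d/4$, then $r\le\eta$ and $\partial_tG_\ell\le C\eta$. Otherwise $r^2\ge a$, and with $U_d=U_d(d,r)\in[9/16,1]$,
\[
\partial_tG_\ell=\dot a+(2-\dot a)U_d\ge2U_d\ge9/8 .
\]

\emph{Case 2: phase (a) with $R_{\ell-1}\le s\le2R_{\ell-1}$.} Again both wells have $U_r\le\eta$. The wall has constant depth, so it contributes at most $C\eta$ to $|\partial_tG_\ell|$. The inner well has $\dot d=2$, and~\eqref{eq:either} applies.

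\emph{Case 3: phase (a) with $s\ge2R_{\ell-1}$.} In the first region of~\eqref{eq:separate}, the induction hypothesis applies. In the second, $\partial_tG_\ell=2$.

\emph{Case 4: phase (b).} If $\norm{\y-\cc}\le2R_{\ell-1}$, the wall has zero gradient, and~\eqref{eq:either} applies because $2-\dot b\ge2$. Otherwise the first well equals its depth, so $\partial_tG_\ell=2-\dot b+\dot b\,U_d\ge2$, because $\dot b\le0$ and $U_d\le1$.

Thus (iv) holds with $c_0=\min\{\eta,1/16\}$.
\end{proof}

The level-$0$ descendants of a block are called its \emph{leaves}. A block of level $\ell$ has $B_1\cdots B_\ell\le M_\ell/M_0$ leaves. By~\eqref{eq:scales},
\[
\frac{B_\ell M_{\ell-1}}{M_\ell}\ge\big(1-5M_\ell^{-3/16}\big)\big(1-2M_\ell^{-1/80}\big)\ge1-7M_\ell^{-1/80}.
\]
By~\eqref{eq:large}, these losses sum to at most $1/2$. Hence the number $J$ of leaves of a block of level $K$ satisfies
\begin{equation}\label{eq:leaves}
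J\ge\frac{T}{2M_0}\ge cT .
\end{equation}

\subsection{The objective.}\label{sec:objective}

Let $G_K$ be a block of level $K$ with exit point $\e$. Let $\psi(t):=t-\frac12(t-T)_+^2+\frac12(t-T-1)_+^2$, which equals $t$ for $t\le T$ and $T+\frac12$ for $t\ge T+1$. Define
\[
F(t,\y):=G_K(\psi(t),\y)-t+(t-T)_+^2+\frac{c_0}2\Big(\sqrt{1+\norm{\y}^2}-1\Big)
\]
and
\[
\mathcal S:=\big\{(t,\y):t>T,\ \norm{\y-\e}\le\sqrt{2T+1}\big\}.
\]

\begin{proposition}\label{prop:objective}
There are absolute constants $L_0,c_1>0$ such that every realization of $F$ belongs to $\mathcal F_n(L_0,2T)$ and satisfies $\norm{\nabla F}>c_1$ outside $\mathcal S$.
\end{proposition}

\begin{proof}
We have $F(\bm0)=0$ and $F\ge-T-1/4$. For $t\ge T$, the first term of $F$ is the well $U(2\psi(t),\norm{\y-\e})$. Smoothness thus follows from Lemmas~\ref{lem:well} and~\ref{lem:block}.

For $t\le R_K$, put $r=\norm{\y}$. Then $\partial_tF\le-1+Cr$ and $\norm{\nabla_{\y}F}\ge c_0r/(2\sqrt{1+r^2})$, so $\norm{\nabla F}\ge c$. For $R_K\le t\le T$, Lemma~\ref{lem:block}(iv) gives $\norm{\nabla F}\ge c_0/2$. For $t>T$ outside $\mathcal S$, the well equals its depth, so $\partial_tF=2\dot\psi-1+2(t-T)\ge1$.
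\end{proof}

\section{Lower complexity analysis.}\label{sec:lower}

This section shows that an algorithm must pay separately for a constant fraction of the leaves. Section~\ref{sec:trunc} removes from $F$ everything that lies beyond a given leaf. Section~\ref{sec:oneleaf} shows that an algorithm making few calls near that leaf cannot notice the removal. Section~\ref{sec:result} sums over the leaves.

Three oracles are treated together, each with its own price $\kappa$ per leaf.
\begin{itemize}
\item[(D)] Exact values and gradients, with $n\ge9$ and $\kappa=1$.
\item[(E)] Exact values, with $n\ge9$ and $\kappa=n$.
\item[(G)] Values plus independent centered Gaussian noise of variance $\sigma^2>0$, with $n\ge23$ and $\kappa=n^2\sigma^2$.
\end{itemize}

\subsection{Truncated objectives.}\label{sec:trunc}

Fix a leaf and let $\uu$ be its direction. Let $G^{(\ell)}$ be its ancestor of level $\ell$, so that $G^{(0)}$ is the leaf and $G^{(K)}=G_K$. Each ancestor occupies a deterministic time interval $[s_\ell,s_\ell+M_\ell]$. Denote this interval by $I_\ell$ for $\ell<K$, and put $I_K:=\R$. Then $I_0\subset I_1\subset\dots\subset I_K$.

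A direction is \emph{past} if it belongs to a round of some ancestor that precedes the round containing the leaf, or to a descendant of such a round. The directions other than $\uu$ and the past ones are \emph{future}, and their collection is denoted by $V$. Applying the formula of phase (a) repeatedly gives
\begin{equation}\label{eq:unroll}
F(t,\y)=G^{(\ell)}(t-s_\ell,\y-\oo_\ell)+P_\ell(t,\y),\qquad s_\ell\le t\le s_\ell+M_\ell,
\end{equation}
where the origin $\oo_\ell$ and the function $P_\ell$ depend only on past directions.

We now define the \emph{hidden part} $D$ of $F$. Put $D=0$ for $t\le s_0+M_0$. For later $t$, let $\ell\ge1$ be the least level with $t\in I_\ell$, and distinguish three situations.
\begin{itemize}
\item[(1)] If $t$ is in phase (b) or (c) of the round of $G^{(\ell)}$ that contains the leaf, put $D:=d-U(d,r)$, where $U(d,r)$ is the first well in the formula of that phase.
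\item[(2)] If $t$ is in a later round of $G^{(\ell)}$, put $D:=2(t-s_\ell)-G^{(\ell)}(t-s_\ell,\y-\oo_\ell)$.
\item[(3)] If $t>T$, put $D:=2\psi(t)-U(2\psi(t),\norm{\y-\e})$.
\end{itemize}
The \emph{truncated objective} is $\tilde F:=F+D$. The next lemma says that it carries little information and that it rarely differs from $F$.

\begin{lemma}\label{lem:trunc}
Fix the past directions.
\begin{itemize}
\item[(i)] $\tilde F$ does not depend on $V$, and it depends on $\uu$ only when $t\in I_0$. In that case $\tilde F(t,\y)$ depends on $\uu$ only through $\uu^\top(\y-\oo_0)$, and its spherical gradient with respect to $\uu$ has norm at most $8R_0^2$.
\item[(ii)] If $t\in I_\ell\setminus I_{\ell-1}$ with $\ell\ge1$, then $0\le D\le3M_\ell$, and $\nabla D=\bm0$ wherever $D=0$.
\item[(iii)] Let $V$ have its original distribution. Let $\uu$ be independent of $V$ and uniform on a sphere of dimension $\mu\ge1$ and radius at least $1/2$, contained in the unit sphere of $\R^{n-1}$. Put $\beta_\ell:=(6M_\ell^{-3/20})^\mu$. Then $\pr(D(\x)>0)\le\beta_\ell$ for every fixed $\x$ with $t\in I_\ell\setminus I_{\ell-1}$, and $\pr(\x\in\mathcal S)\le\beta_K$ for every fixed $\x$.
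\end{itemize}
\end{lemma}

\begin{proof}
(i) Before $I_0$, the function $F$ involves only past directions. After $I_0$, adding $D$ replaces each term that involves $\uu$ or $V$ by its deterministic depth; see~\eqref{eq:unroll}. On $I_0$, put $\y'=\y-\oo_0$. The well in~\eqref{eq:leaf} has
\[
r^2=\norm{\y'}^2-2\lambda R_0\,\uu^\top\y'+\lambda^2R_0^2 ,
\]
and $U$ is a $2$-Lipschitz $C^1$ function of $r^2$. The gradient in $\uu$ therefore has norm at most $4R_0\norm{\y'}$. By Lemma~\ref{lem:block}(ii), it vanishes if $\norm{\y'}\ge2R_0$.

(ii) The bounds follow from $0\le U\le d$ and Lemma~\ref{lem:block}(ii). For $t>s_0+M_0$, the formulas for $D$ match to first order at their junctions, as in Part~2 of the proof of Lemma~\ref{lem:block}. So $D$ is $C^1$ and nonnegative there, and its zeros are critical points. Before $I_0$, it vanishes identically.

(iii) A uniform point on a $\mu$-dimensional sphere of radius $\varrho$ lies in a given ball of radius $\delta$ with probability at most $(\delta/\varrho)^\mu$. Indeed, for $\delta<\varrho$ the ball cuts out a cap smaller than a hemisphere with base radius at most $\delta$, and such a cap has at most the area of a hemisphere of radius $\delta$. We apply this fact to one direction, conditioning on all the others. Let $i$ be the round of $G^{(\ell)}$ that contains the leaf.

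In situation (1), $D(\x)>0$ requires $\y-\oo_\ell$ to be within $\sqrt{2M_\ell}$ of $(1-\lambda)(\cc_{i-1}+\e')+\lambda\cc_i$. Here $\e'/R_{\ell-1}$ is $\uu$ if $\ell=1$ and a future direction if $\ell\ge2$, while $\cc_i/R_\ell$ is a future direction. One of $1-\lambda$ and $\lambda$ is at least $1/2$. So we may take $\varrho\ge R_{\ell-1}/4$, and~\eqref{eq:scales} gives $\delta/\varrho\le6M_\ell^{-3/20}$.

In situation (2), say in round $i'>i$, Lemma~\ref{lem:block}(ii) requires $\y-\oo_\ell$ to be within $3R_{\ell-1}$ of $(1-\lambda)\cc_{i'-1}+\lambda\cc_{i'}$. Both points come from future directions. So $\varrho\ge R_\ell/2$, and again $\delta/\varrho\le6M_\ell^{-3/20}$.

In situation (3), and for the event $\x\in\mathcal S$, the point $\e/R_K$ is a future direction because $K\ge1$. Here $\delta=\sqrt{2T+1}\le R_{K-1}$ and $\varrho=R_K$.

Since future directions lie on a sphere of dimension $n-2\ge\mu$, all these probabilities are at most $\beta_\ell$.
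\end{proof}

Since $3/20-1/7=1/140$, condition~\eqref{eq:large} gives
\begin{equation}\label{eq:sum}
\sum_{\ell\ge1}2^\ell M_\ell^{\nu}\beta_\ell\le\sum_{\ell\ge1}2^\ell\big(6M_\ell^{-1/140}\big)^\mu\le e^{-30\mu}\qquad\text{whenever }\mu\ge7\nu\ge7 .
\end{equation}
The cases $\nu=1$ and $\nu=3$ are the source of the thresholds $n\ge9$ and $n\ge23$.

\subsection{The cost of one leaf.}\label{sec:oneleaf}

Let $N_\ell$ be the number of calls whose time lies in $I_\ell$. Define the \emph{budgets}
\[
k_0:=\gamma\kappa\quad\text{with}\quad\gamma:=\frac1{100R_0^4},\qquad\qquad k_\ell:=2^\ell M_\ell\,\kappa\quad(1\le\ell\le K).
\]
Because $M_0<M_*^{16/13}$, the number $\gamma$ is bounded below by an absolute constant.

\begin{lemma}\label{lem:oneleaf}
Run any algorithm on the random objective $F$ with oracle (D), (E), or (G). Then, for every leaf,
\[
\pr\big(\hat\x\in\mathcal S\text{ and }N_\ell\le k_\ell\text{ for all }0\le\ell\le K\big)\le1/4 .
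\]
\end{lemma}

\begin{proof}
Condition on the internal randomness of the algorithm and on the past directions. Modify the algorithm so that it aborts, with no output, instead of making a call that would exceed a budget. It then makes at most $k_K$ calls, and it remains to bound the probability that it returns a point of $\mathcal S$. We compare its run on $F$ with its run on $\tilde F$.

\medskip\noindent\textbf{Case 1: oracles (D) and (E).}
Let $k=\lfloor k_0\rfloor$, so that $k\le n/100$, and $k=0$ for oracle (D). By Lemma~\ref{lem:trunc}(i), the run on $\tilde F$ is determined by at most $k$ adaptively chosen linear measurements of $\uu$. By orthonormalizing them, and adding more if necessary, we may assume that exactly $k$ orthonormal measurements are made.

By rotational invariance and induction on the measurements, $\uu$ is conditionally uniform on a sphere of dimension $\mu=n-2-k$. The radius $\varrho$ of this sphere satisfies $\E[1-\varrho^2]=k/(n-1)$, because each measurement removes, on average, a fraction of the squared radius equal to the reciprocal of the remaining ambient dimension. Markov's inequality gives $\pr(\varrho<1/2)\le1/50$. Also, $\mu\ge\max\{7,n/2\}$.

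Given the measurements, the calls and the output of the run on $\tilde F$ are fixed, and $V$ is independent of $\uu$ with its original distribution. Suppose that $\varrho\ge1/2$. By Lemma~\ref{lem:trunc}(iii) and~\eqref{eq:sum} with $\nu=1$, the conditional probability that some call has $D>0$, or that the output lies in $\mathcal S$, is at most
\[
\sum_{\ell=1}^Kk_\ell\beta_\ell+\beta_K\le(n+1)e^{-15n}.
\]
If no call has $D>0$, the runs on $F$ and $\tilde F$ coincide; for oracle (D) this uses Lemma~\ref{lem:trunc}(ii). The required probability is therefore at most $1/50+(n+1)e^{-15n}\le1/4$.

\medskip\noindent\textbf{Case 2: oracle (G).}
Let $\mathcal H$ be the sequence of answers, which determines the calls $\x_i$ and the output. Let $\pr$ and $\tilde\pr$ be the joint laws of $(\uu,V,\mathcal H)$ for the runs on $F$ and on $\tilde F$. Define
\[
\mathcal E:=\sigma^{-2}\sum_iD(\x_i)^2,\qquad\mathcal B:=\{\mathcal E>1/25\}\cup\{\hat\x\in\mathcal S\}.
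\]
It suffices to show that $\pr(\mathcal B)\le1/4$.

\emph{Step 1: change of measure.} Fix $(\uu,V)$, and stop the run just before the first call that would raise the partial sum of $\mathcal E$ above $1/25$. The stopped run determines whether $\mathcal B$ occurs. By the chain rule, the Kullback--Leibler divergence between the two laws of the stopped run is at most $\frac12\cdot\frac1{25}$. Pinsker's inequality and averaging over $(\uu,V)$ give
\begin{equation}\label{eq:pinsker}
\pr(\mathcal B)\le\tilde\pr(\mathcal B)+1/10 .
\end{equation}

\emph{Step 2: $\mathcal B$ is rare for a fixed history.} Fix $\mathcal H$, and draw $(\uu,V)$ from its original distribution, so that $\mu=n-2\ge21$. Lemma~\ref{lem:trunc} and~\eqref{eq:sum} with $\nu=3$ show that the mean of $\mathcal E$ is at most
\[
\sigma^{-2}\sum_{\ell=1}^Kk_\ell(3M_\ell)^2\beta_\ell=9n^2\sum_{\ell=1}^K2^\ell M_\ell^3\beta_\ell\le9n^2e^{-15n}.
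\]
Hence $\mathcal B$ has probability at most $(225n^2+1)e^{-15n}\le e^{-12n}$.

\emph{Step 3: the history carries little information.} Under $\tilde\pr$, the density $p_{\uu}(\mathcal H)$ of the answers does not depend on $V$. So the mutual information $\mathcal I$ between $(\uu,V)$ and $\mathcal H$ equals that between $\uu$ and $\mathcal H$. We bound it by the Fisher information, as in~\cite{ALPC}. Applying the second inequality of~\eqref{eq:sphere} to $\uu\mapsto\sqrt{p_{\uu}(\mathcal H)}$ and integrating over $\mathcal H$ gives
\[
\mathcal I\le\frac1{2(n-2)}\,\tilde\E\norm{\nabla_{\uu}\log p_{\uu}(\mathcal H)}^2 .
\]
The score equals $\sigma^{-1}\sum_i\zeta_i\nabla_{\uu}\tilde F(\x_i)$, where $\zeta_i$ is the standard Gaussian noise of call $i$. Its summands are martingale differences. By Lemma~\ref{lem:trunc}(i), at most $k_0$ of the gradients are nonzero, and each has norm at most $8R_0^2$. Thus
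\[
\mathcal I\le\frac{64R_0^4k_0}{2(n-2)\sigma^2}\le\frac{n^2}{2(n-2)}\le n .
\]

\emph{Step 4: conclusion.} The quantity $\mathcal I$ is the divergence of $\tilde\pr$ from the product of its marginals, and by Step~2 this product gives $\mathcal B$ probability at most $e^{-12n}$. The data processing inequality for the indicator of $\mathcal B$ yields $12n\,\tilde\pr(\mathcal B)\le\mathcal I+\log2$, which is Fano's inequality. Hence $\tilde\pr(\mathcal B)\le1/10$, and~\eqref{eq:pinsker} completes the proof.
\end{proof}

\subsection{Minimax complexity result.}\label{sec:result}

Summing Lemma~\ref{lem:oneleaf} over the leaves gives the lower bounds.

\begin{theorem}\label{thm:lower}
There are absolute constants $c,\Lambda_0>0$ such that, whenever $L\Delta/\epsilon^2\ge\Lambda_0$, every correct algorithm has cost at least
\begin{itemize}
\item[(i)] $c\,L\Delta/\epsilon^2$, if $n\ge9$ and calls return exact values and gradients;
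\item[(ii)] $c\,nL\Delta/\epsilon^2$, if $n\ge9$ and calls return exact values;
\item[(iii)] $c\,n^2\sigma^2L^3\Delta/\epsilon^6$, if $n\ge23$ and calls return values plus independent centered Gaussian noise of variance $\sigma^2$.
\end{itemize}
\end{theorem}

\begin{proof}
Consider first an algorithm that, run on the random objective $F$, makes $N$ calls and returns a point of $\mathcal S$ with probability at least $1/2$. Write $N_\ell(j)$ for the count $N_\ell$ associated with leaf $j$. By Lemma~\ref{lem:oneleaf} and Markov's inequality,
\[
\frac14\le\sum_{\ell=0}^K\frac{\E[N_\ell(j)]}{k_\ell}\qquad\text{for every leaf }j .
\]
Distinct blocks of the same level occupy disjoint time intervals, and a block of level $\ell$ has at most $M_\ell/M_0$ leaves. Therefore $\sum_jN_\ell(j)\le(M_\ell/M_0)N$. Summing over the $J$ leaves gives
\[
\frac J4\le\E[N]\Big(\frac1{\gamma\kappa}+\sum_{\ell\ge1}\frac1{2^\ell M_0\kappa}\Big)\le\frac{2\,\E[N]}{\gamma\kappa}.
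\]
By~\eqref{eq:leaves}, $\E[N]\ge c\kappa T$. So at least one realization of $F$ requires this many calls in expectation.

It remains to rescale. Let
\[
\alpha:=\frac{L_0\epsilon^2}{c_1^2L},\qquad\omega:=\frac{L_0\epsilon}{c_1L},\qquad T:=\frac\Delta{2\alpha},\qquad f(\x):=\alpha F(\x/\omega).
\]
If $\Lambda_0$ is large enough, then $T\ge M_*^{16/13}$. By Proposition~\ref{prop:objective}, $f\in\mathcal F_n(L,\Delta)$, and $\norm{\nabla f(\x)}\le\epsilon$ implies $\x/\omega\in\mathcal S$. Noise of standard deviation $\sigma$ on $f$ corresponds to noise of standard deviation $\sigma/\alpha$ on $F$. Taking $\kappa=1$, $\kappa=n$, and $\kappa=n^2\sigma^2/\alpha^2$ proves (i), (ii), and (iii).
\end{proof}

Gradient descent attains the bound in (i) up to a constant. For function values, the two halves of the analysis combine into the main result.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C,\Lambda_0>0$ such that, for all $n\ge23$, $\sigma\ge0$, and $L\Delta/\epsilon^2\ge\Lambda_0$,
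\[
c\Big(\frac{nL\Delta}{\epsilon^2}+\frac{n^2\sigma^2L^3\Delta}{\epsilon^6}\Big)\le\mathcal N\le C\Big(\frac{nL\Delta}{\epsilon^2}+\frac{n^2\sigma^2L^3\Delta}{\epsilon^6}\Big).
\]
The same bounds hold for all $n\ge9$ if $n\sigma^2L^2\le\epsilon^4$. The lower bound holds even if the noise is known to be additive Gaussian. The upper bound is attained by Algorithm~1 without Step~[3] for every $p$, and with Step~[3] for $p\ge n^{1/3}$.
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. An algorithm with exact values can add Gaussian noise to them itself, so Theorem~\ref{thm:lower}(ii) also holds under Gaussian noise. The larger of the bounds (ii) and (iii) is at least $c\Psi/2$. If $n\sigma^2L^2\le\epsilon^4$, then (ii) alone suffices.
\end{proof}

One would like Theorem~\ref{thm:main} to hold in every dimension, but it does not. For $\sigma=0$ it fails when $n\le2$, by~\cite{CBS,HZ}. The next result, proved in the Appendix, shows that with large noise it fails in higher dimensions as well.

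\begin{proposition}\label{prop:low}
If $n\le5$ and $\Lambda\ge2$, then
\[
\mathcal N\le C(\log\Lambda)^6\Big(\Lambda^{5/2}+\frac{\sigma^2L^2}{\epsilon^4}\Lambda^{1/2}\Big).
\]
In particular, $\mathcal N/\Psi\to0$ as $\Lambda\to\infty$ with $\sigma L/\epsilon^2\ge\Lambda$.
\end{proposition}

\section*{Conclusion.}

Under independent noise, the evaluation complexity of smooth nonconvex derivative-free optimization is of order $nL\Delta\epsilon^{-2}+n^2\sigma^2L^3\Delta\epsilon^{-6}$ in every dimension $n\ge23$, and a STARS-type method attains it with subspaces of any dimension. With exact oracles, the classical rates are optimal in every dimension $n\ge9$.

The analysis does not locate the exact dimension thresholds. The cases $6\le n\le22$ with noise and $3\le n\le8$ without noise remain open. The absolute constants in the lower bound are very large and were not optimized. The noise term also relies on the independence of the evaluations, and does not apply when common random numbers are available.

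\begin{thebibliography}{99}\small

\bibitem{Aaronson} S.~Aaronson, \emph{Lower bounds for local search by quantum arguments}, SIAM J. Comput., 35 (2006).

\bibitem{ACPT} A.~Akhavan, E.~Chzhen, M.~Pontil, and A.~B. Tsybakov, \emph{Gradient-free optimization of highly smooth functions: improved analysis and a new algorithm}, arXiv:2306.02159, 2023.

\bibitem{AZ} Z.~Allen-Zhu, \emph{How to make the gradients small stochastically: even faster convex and nonconvex SGD}, NeurIPS, 2018.

\bibitem{ALPC} E.~Aras, K.-Y. Lee, A.~Pananjady, and T.~A. Courtade, \emph{A family of Bayesian Cram\'er--Rao bounds, and inequalities for log-concave priors}, IEEE ISIT, 2019.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BCMS} J.~Blanchet, C.~Cartis, M.~Menickelly, and K.~Scheinberg, \emph{Convergence rate analysis of a stochastic trust-region method via supermartingales}, INFORMS J. Optim., 1 (2019).

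\bibitem{BM} S.~Bubeck and D.~Mikulincer, \emph{How to trap a gradient flow}, COLT, 2020.

\bibitem{CDHS} Y.~Carmon, J.~C. Duchi, O.~Hinder, and A.~Sidford, \emph{Lower bounds for finding stationary points I}, Math. Program., 184 (2020).

\bibitem{CS} A.~Chaudhry and K.~Scheinberg, \emph{On complexity of model-based derivative-free methods}, arXiv:2510.14935, 2025.

\bibitem{CMS} R.~Chen, M.~Menickelly, and K.~Scheinberg, \emph{Stochastic optimization using a trust-region method and random models}, Math. Program., 169 (2018).

\bibitem{CBS} S.~Chewi, S.~Bubeck, and A.~Salim, \emph{On the complexity of finding stationary points of smooth functions in one dimension}, ALT, 2023.

\bibitem{DSC} K.~J. Dzahini, S.~Shashaani, and C.~Cartis, \emph{Sample complexity and scalability of adaptive-sampling trust-region methods for zeroth-order stochastic optimization, Part~I: common random numbers meet supermartingales}, arXiv:2611.10296, 2026.

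\bibitem{DW} K.~J. Dzahini and S.~M. Wild, \emph{Stochastic trust-region algorithm in random subspaces with convergence and expected complexity analyses}, arXiv:2207.06452, 2022.

\bibitem{GL} S.~Ghadimi and G.~Lan, \emph{Stochastic first- and zeroth-order methods for nonconvex stochastic programming}, SIAM J. Optim., 23 (2013).

\bibitem{HSP} Y.~Ha, S.~Shashaani, and R.~Pasupathy, \emph{Complexity of zeroth- and first-order stochastic trust-region algorithms}, preprint, 2024.

\bibitem{HZ} A.~Hollender and M.~Zampetakis, \emph{The computational complexity of finding stationary points in non-convex optimization}, arXiv:2310.09157, 2023.

\bibitem{JSX} B.~Jin, K.~Scheinberg, and M.~Xie, \emph{Sample complexity analysis for adaptive optimization algorithms with stochastic oracles}, Math. Program., 209 (2025).

\bibitem{NS} Y.~Nesterov and V.~Spokoiny, \emph{Random gradient-free minimization of convex functions}, Found. Comput. Math., 17 (2017).

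\bibitem{PTJ} Y.~Peng, Z.~Tang, and W.~Jia, \emph{Lower bounds for smooth nonconvex zeroth-order optimization: the price of determinism under low curvature trace}, arXiv:2610.27550, 2026.

\bibitem{RVZ} F.~Rinaldi, L.~N. Vicente, and D.~Zeffiro, \emph{Stochastic trust-region and direct-search methods: a weak tail bound condition and reduced sample sizing}, arXiv:2202.11074, 2022.

\bibitem{Shamir} O.~Shamir, \emph{On the complexity of bandit and derivative-free stochastic convex optimization}, COLT, 2013.

\bibitem{SCD} S.~Shashaani, C.~Cartis, and K.~J. Dzahini, \emph{Sample complexity and scalability of adaptive-sampling trust-region methods for zeroth-order stochastic optimization, Part~II: a new pathwise analysis with randomized subspaces}, arXiv:2611.18174, 2026.

\bibitem{Vavasis} S.~A. Vavasis, \emph{Black-box complexity of local minimization}, SIAM J. Optim., 3 (1993).

\bibitem{XY} Y.~Xia and X.-T. Yuan, \emph{On global joint lower bounds in zeroth-order nonconvex optimization}, arXiv:2610.19652, 2026.

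\bibitem{ZSS} H.~Zhou, M.~Sugiyama, and T.~Suzuki, \emph{Finding stationary points under higher-order smoothness: trapping algorithms and first-order lower bounds}, arXiv:2610.02791, 2026.

\end{thebibliography}

\section*{Appendix.}

The two deferred proofs are given here.

\subsubsection*{Proof of Lemma~\ref{lem:well}.}

\begin{proof}
Where $d>0$ and $r>0$, the gradient in $(t,\y)$ is $\nabla W=U_r\nabla r+U_d\nabla d$, with $\norm{\nabla r}\le C$. This expression is continuous across $r^2=d$. It tends to zero as $r\to0$ with $d>0$. It also tends to zero as $d\to0$, since $U_r\le4\sqrt d$ and $|\dot d|\le C\sqrt d$. At a time with $d=0$, the bound $0\le W\le d$ shows that $W$ is differentiable with zero gradient. So $W$ is $C^1$, and the statements about its gradient follow. The second inequality in~\eqref{eq:well} uses $U_d\le r/\sqrt d$.

Where $0<r^2<d$, away from the breakpoints in time,
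\[
\nabla^2W=U_{rr}\nabla r\nabla r^\top+U_r\nabla^2r+U_{rd}(\nabla r\nabla d^\top+\nabla d\nabla r^\top)+U_{dd}\nabla d\nabla d^\top+U_d\nabla^2d .
\]
In this region,
\[
|U_{rr}|\le8,\qquad|U_{rd}|\le4/\sqrt d,\qquad|U_{dd}|\le2/d,\qquad U_r\le4\min\{\norm{\y-\z},\sqrt d\},
\]
and $\norm{\nabla^2r}\le C/\norm{\y-\z}+\norm{\ddot\z}+|\ddot w|$. By~\eqref{eq:admissible}, every term of $\nabla^2W$ is bounded by $C$. Elsewhere, $W$ equals $0$ or $d(t)$. The boundaries between these regions lie in finitely many algebraic hypersurfaces, which a generic segment meets finitely often. Integrating along such segments and using the continuity of $\nabla W$ gives the Lipschitz bound.
\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:low}.}

\begin{proof}
The method combines grid search~\cite{Vavasis} with recursive regularization~\cite{AZ}. After rescaling, we may assume that $L=\epsilon=1$ and $\Delta=\Lambda$; the noise level becomes $\sigma L/\epsilon^2$. Let
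\[
m=\lceil\log_2(16\Lambda)\rceil,\qquad d_k=2^{-k}\Lambda,\qquad\lambda_k=\frac1{64m^2d_k},\qquad r_k=8md_k .
\]
Then $d_m\le1/16<d_{m-1}$ and $\sum_{k<m}2\lambda_k\le1$. Start from $f_0=f$ and $\x_0=\bm0$. For $k<m$, put $f_{k+1}:=f_k+\lambda_k\norm{\cdot-\x_k}^2$. Each $f_k$ has a $2$-Lipschitz gradient.

We maintain the invariant $f_k(\x_k)\le\inf f_k+d_k$. It implies that $f_{k+1}$ has a minimizer within distance $\sqrt{d_k/\lambda_k}=r_k$ of $\x_k$. Take a $(\sqrt{d_k}/2)$-net of that ball with at most $Cm^5d_k^{5/2}$ points. One of them is within $d_k/4$ of the minimum value of $f_{k+1}$. Estimate $f$ at every point of the net to accuracy $d_k/8$, and let $\x_{k+1}$ minimize the resulting estimate of $f_{k+1}$. If the estimates are accurate, the invariant is preserved.

With the median-of-means estimator, $Cm(1+\sigma^2/d_k^2)$ calls per point make all estimates of all stages accurate with probability at least $1/2$. The total number of calls is then at most $Cm^6(\Lambda^{5/2}+\sigma^2\Lambda^{1/2})$.

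Finally, the invariant gives $\norm{\nabla f_m(\x_m)}\le\sqrt{4d_m}\le1/2$. Since $\norm{\x_m-\x_k}\le2r_k$,
\[
\norm{\nabla f(\x_m)}\le\frac12+\sum_{k<m}4\lambda_kr_k=1 .\qedhere
\]
\end{proof}

\end{document}
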